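\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\title{Systems of linear forms with a given Lagrange constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\renewcommand{\vec}[1]{\mathbf{#1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\maketitle

\begin{abstract}
  We show that for matrices of any size and for any norms Hall's ray reaches the top of the
  Lagrange spectrum up to a factor polynomial in the dimension.
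\end{abstract}

\section{The classical spectrum}

As $\alpha$ runs through the real numbers, the quantity
\[ \liminf_{q\to\infty}\ q\min_{p\in\Z}|q\alpha-p| \]
runs through the \emph{Lagrange spectrum}, whose largest element is $1/\sqrt5=0.447\ldots$\,.
M.~Hall \cite{Hall} discovered that all sufficiently small positive numbers belong to this set.
G.~Freiman found the longest segment $[0,\lambda^*]$ contained in it, with
$\lambda^*=0.220\ldots$ (see \cite{CF}). Thus this segment, called \emph{Hall's ray}, covers about
half of the range of the spectrum.

In higher dimensions one may therefore ask two questions: whether there is a ray, and what part of
the range it covers. Our main concern is the second one.

\section{Systems of linear forms}

Fix positive integers $m$, $n$ with $d=m+n\geq3$. Fix arbitrary norms in $\R^n$ and $\R^m$, both
denoted by $|\cdot|$. The \emph{Lagrange constant} of a real $m\times n$ matrix $\Theta$ is
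\[ \lambda(\Theta)=\liminf_{\vec x\in\Z^n,\ |\vec x|\to\infty}\
   |\vec x|^n\min_{\vec y\in\Z^m}|\Theta\vec x-\vec y|^m. \]
Let $\LL$ be the set of values of $\lambda$, and let
\[ C=\sup\LL \]
be the corresponding Diophantine approximation constant. Its value is unknown, apart from the case
of the Euclidean plane, where H.~Davenport and K.~Mahler found $C=2/\sqrt{23}$.

For one linear form in two variables and the Euclidean norm, O.~German and N.~Moshchevitin
\cite{GM} constructed forms with $\lambda=c+O(c^2)$ for every small $c>0$. In the same paper they
recalled the old problem of finding Hall's ray for simultaneous approximations, for linear forms,
and for general matrices. The following theorem is due to D.~Kleinbock \cite{Kl}.

\begin{theorem} \label{t:Kleinbock}
  The closure of $\LL$ is $[0,C]$.
\end{theorem}

This theorem does not say that any particular positive number belongs to $\LL$, nor that $\LL$ is
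uncountable.

\section{Simultaneous approximations}

More is known for $n=1$. R.~Akhunzhanov and N.~Moshchevitin \cite{AM} placed $\lambda$ in short
intervals near zero. Y.~Cheung, Z.\,W.~Wang and R.~Zhang \cite{CWZ} obtained Hall's ray for $m=2$.
Y.~Wei and B.~Yang \cite{WY} then proved

\begin{theorem} \label{t:WY}
  Let $n=1$, $m\geq2$. For every norm in $\R^m$ there is a $c_0>0$ such that $[0,c_0]\subset\LL$.
\end{theorem}

They also allow weights and estimate the Hausdorff dimension of the level sets. For $m=n$ and the
sup-norms, B.~Ward observed that scalar matrices carry the classical ray into $\LL$ (see
\cite[Section 1.2]{Kl}). These results concern small values of $\lambda$, and they do not compare
the length of the ray with $C$.

\section{The length of Hall's ray}

Our main result gives the ray for all $m$, $n$ and all norms, and makes this comparison.

\begin{theorem} \label{t:main}
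  If $m\neq n$, then
  \[ \Big[0,\frac{C}{10\,d^4}\Big]\subset\LL. \]
  If $m=n$, then $[0,d^{-A}C]\subset\LL$, where $A$ is an absolute constant. Each number in these
  segments is the Lagrange constant of a continuum of matrices in every non-empty open set.
\end{theorem}

The known upper and lower bounds for $C$ differ by a factor exponential in $d$. So
Theorem~\ref{t:main} locates the end of the ray relative to $C$ much more accurately than $C$ itself
is known. In the scale in which simultaneous approximations are usually measured, the ray is
asymptotically the whole spectrum. Indeed, extracting $m$-th roots gives

\begin{corollary}
  For every norm in $\R^m$, $m\geq2$, the numbers
  \[ \liminf_{q\to\infty}\ q^{1/m}\min_{\vec y\in\Z^m}|q\pmb\alpha-\vec y|,\qquad
     \pmb\alpha\in\R^m, \]
  whose supremum is $C^{1/m}$, fill a segment $[0,(1-\e_m)C^{1/m}]$, where $\e_m=O(m^{-1}\log m)$
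  does not depend on the norm.
\end{corollary}

We also obtain a bound which does not involve $C$. Let $\omega$ be the product of the volumes of
the two unit balls. Minkowski's theorem gives $C\leq2^d/\omega$.

\begin{corollary} \label{cor:explicit}
  There is an absolute constant $B$ such that $[0,d^{-B}/\omega]\subset\LL$.
\end{corollary}

The proof of Theorem \ref{t:main} starts from an extremal lattice, of which nothing is known except
its existence. We show that it has a sublattice of polynomial index with an automorphism very close
to the identity. Such an automorphism lets a trajectory branch at almost no cost, and the branching
can be used to adjust the Lagrange constant exactly.

We use the correspondence between matrices and trajectories of lattices due to S.\,G.~Dani
\cite{Dani}. The idea of changing the Lagrange constant continuously by block diagonal
transformations is taken from \cite{Kl}. Trajectories glued from pieces, with the accumulated block
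diagonal transformation kept under control, appear in \cite{CWZ} for an explicit system in
dimension three.

\section{Lattices and small shears} \label{sec:lattices}

For $\vec z=(\vec x,\vec y)\in\R^n\times\R^m$ put
\[ |\vec z|=\max(|\vec x|,|\vec y|),\qquad F(\vec z)=|\vec x|^n|\vec y|^m\leq|\vec z|^d. \]
By $\|\cdot\|$ we denote operator norms. For a lattice $\Lambda\subset\R^d$ put
\[ \mu(\Lambda)=\inf\{F(\vec z)\,:\,\vec z\in\Lambda\setminus\{\vec 0\}\}. \]
Let $X$ be the space of lattices of determinant $1$. The function $\mu$ is upper semicontinuous on
$X$, and by Mahler's criterion the sets $\{\mu\geq c\}$, $c>0$, are compact. Consider the operators
\begin{gather*}
  g_t(\vec x,\vec y)=(e^{-t/n}\vec x,\,e^{t/m}\vec y), \\
  U_\Theta(\vec x,\vec y)=(\vec x,\,\vec y+\Theta\vec x),\qquad
  V_\Xi(\vec x,\vec y)=(\vec x+\Xi\vec y,\,\vec y).
\end{gather*}
The flow $g_t$ preserves $F$ and $\mu$. Denote by $\mathcal U$ and $\mathcal V$ the groups of all
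$U_\Theta$ and of all $V_\Xi$, and by $Z$ the group of block diagonal operators of determinant $1$.
The group $Z$ commutes with the flow and normalizes $\mathcal U$ and $\mathcal V$. With
$\kappa=1/m+1/n$ we have
\[ g_tU_\Theta g_{-t}=U_{e^{\kappa t}\Theta},\qquad g_tV_\Xi g_{-t}=V_{e^{-\kappa t}\Xi}. \]
Every operator of determinant $1$ close to the identity $I$ can be written as $U^{-1}Vh$ with
$U\in\mathcal U$, $V\in\mathcal V$, $h\in Z$ close to $I$.

Put $\Lambda_\Theta=U_\Theta\Z^d$ and, for $Q>0$,
\[ \lambda_Q(\Theta)=\inf\{F(\vec x,\vec y)\,:\,(\vec x,\vec y)\in\Lambda_\Theta,\ |\vec x|\geq Q\}. \]
Each $\lambda_Q$ is upper semicontinuous, and $\lambda_Q$ increases to $\lambda$ as $Q\to\infty$.

Let $C^*=\max_X\mu$. Then
\begin{equation} \label{eq:C}
  0<C\leq C^*.
\end{equation}
The first inequality is the existence of badly approximable matrices. For the second, let
$\lambda_Q(\Theta)>c>0$. No non-zero point of $\Lambda_\Theta$ has $\vec y=\vec 0$, so the non-zero
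points with $|\vec x|<Q$ have $|\vec y|$ bounded away from zero and go to infinity under $g_t$.
Hence $g_t\Lambda_\Theta$ has a limit point as $t\to+\infty$, and $\mu\geq c$ at this point. In fact
$C=C^*$ (see \cite{Kl}), but we shall simply prove Theorem \ref{t:main} with $C^*$ in place of $C$.

\begin{definition}
  A lattice $\Lambda$ is \emph{recurrent} if $g_{t_i}\Lambda\to\Lambda$ for some $t_i\to+\infty$.
\end{definition}

We write a linear form on $\R^d$ as $\xi=(\varphi,\chi)$, meaning that
$\xi(\vec x,\vec y)=\varphi(\vec x)+\chi(\vec y)$. The operator $\vec z\mapsto\xi(\vec z)\vec v$ is
denoted by $\vec v\otimes\xi$.

\begin{definition}
  Let $\vec v=(\vec a,\vec b)$, $\xi=(\varphi,\chi)$. The operator $N=\vec v\otimes\xi$ is a
  \emph{small shear} of a lattice $\Lambda$ if

  $1)$ $\xi(\vec v)=0$ and $N\Lambda\subset\Lambda$;

  $2)$ $\|N\|\leq1/(4d)$;

  $3)$ $\tau=\varphi(\vec a)$ is positive and $\log(1+\tau)/\log(1-\tau)$ is irrational.
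\end{definition}

Note that $\tau\leq\|N\|$ and $\chi(\vec b)=-\tau$. Since $N^2=0$, the operators $I\pm N$ are
automorphisms of $\Lambda$. With $N$ we associate the one-parameter subgroup
\begin{equation} \label{eq:k}
  k(s)=\exp\Big(\frac s\tau\diag(\vec a\otimes\varphi,\ \vec b\otimes\chi)\Big)
      =\diag\Big(I+\frac{e^s-1}{\tau}\,\vec a\otimes\varphi,\
                 I+\frac{1-e^{-s}}{\tau}\,\vec b\otimes\chi\Big)
\end{equation}
of $Z$. It multiplies $\vec a$ by $e^s$ and $\vec b$ by $e^{-s}$.

We shall derive Theorem \ref{t:main} from the following statement about an individual lattice.

\begin{theorem} \label{t:shears}
  Let $\Lambda\in X$ be recurrent, $\mu(\Lambda)>0$. Let $N_1,\ldots,N_r$ be small shears of
  $\Lambda$, and let $H$ be the group generated by their one-parameter subgroups
  $k_1(s),\ldots,k_r(s)$. Suppose that
  \begin{equation} \label{eq:descent}
    \inf_{k\in H}\mu(k\Lambda)=0.
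  \end{equation}
  Then for every $c$ with $0<c\leq\mu(\Lambda)/2$ each non-empty open set of matrices contains a
  continuum of $\Theta$ with $\lambda(\Theta)=c$.
\end{theorem}

\section{Proof of Theorem \ref{t:shears}}

\subsection{Bridges}

For $h\in Z$ and any lattice $\Gamma$ we have
\begin{equation} \label{eq:lipschitz}
  \mu(h\Gamma)\leq\|h\|^d\mu(\Gamma).
\end{equation}
In particular, $\mu(h\Gamma)$ is a continuous function of $h\in Z$.

We call $\Gamma$ a \emph{bridge from $\Lambda'$ to $\Lambda''$} if
$\Gamma=U_\Theta\Lambda'=V_\Xi\Lambda''$ for some $\Theta$, $\Xi$. The trajectory of such a lattice
follows that of $\Lambda'$ in the past and that of $\Lambda''$ in the future. For every $h\in Z$ the
lattice $h\Gamma$ is then a bridge from $h\Lambda'$ to $h\Lambda''$.

\begin{lemma} \label{l:bridge}
  Let $\Gamma=U_\Theta\Lambda'=V_\Xi\Lambda''$ and $\|\Theta\|\,\|\Xi\|\leq\nu^2$, $\nu\geq0$. Then
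  \[ \mu(\Gamma)\geq(1+\nu)^{-d}\min\big(\mu(\Lambda'),\mu(\Lambda'')\big). \]
  If $\Lambda''$ is recurrent, then $\mu(\Gamma)\leq\mu(\Lambda'')$.
\end{lemma}

\begin{proof}
  Let $(\vec x,\vec y)$ be a non-zero point of $\Gamma$. Since
  $|\Theta\vec x|\,|\Xi\vec y|\leq\nu^2|\vec x|\,|\vec y|$, either $|\Theta\vec x|\leq\nu|\vec y|$ or
  $|\Xi\vec y|\leq\nu|\vec x|$. In the first case take the point
  $(\vec x,\vec y-\Theta\vec x)\in\Lambda'$, and in the second the point
  $(\vec x-\Xi\vec y,\vec y)\in\Lambda''$. This point is non-zero, and the value of $F$ at it is at
  most $(1+\nu)^dF(\vec x,\vec y)$.

  If $g_{t_i}\Lambda''\to\Lambda''$ with $t_i\to+\infty$, then $g_{t_i}\Gamma\to\Lambda''$. The
  second statement follows by semicontinuity.
\end{proof}

\subsection{Gluing lemma}

For the rest of this section $\Lambda$ and $c$ are as in Theorem \ref{t:shears}. We say that $\Theta$
is \emph{of type} $h\in Z$ if $\Lambda_\Theta=V_\Xi h\Lambda$ for some $\Xi$. In this case
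\begin{equation} \label{eq:type}
  \lambda(\Theta)\geq\mu(h\Lambda).
\end{equation}
Indeed, if $(\vec x,\vec y)\in\Lambda_\Theta$, $|\vec x|\to\infty$ and $F(\vec x,\vec y)$ stays
bounded, then $\vec y\to\vec 0$. So the value of $F$ at $(\vec x-\Xi\vec y,\vec y)\in h\Lambda$ is
$(1+o(1))F(\vec x,\vec y)$.

\begin{lemma} \label{l:gluing}
  Let $\Theta$ be of type $h$, and let $\Gamma$ be a bridge from $h\Lambda$ to $h'\Lambda$, where
  $h'\in Z$ and $\mu(\Gamma)>0$. Then there are matrices $\Theta_i\to\Theta$ of types
  $g_{-t_i}f_ih'$, where $f_i\to I$ in $Z$, such that for every $Q>0$
  \[ \min\big(\lambda_Q(\Theta),\mu(\Gamma)\big)\leq\liminf_{i\to\infty}\lambda_Q(\Theta_i)
     \leq\limsup_{i\to\infty}\lambda_Q(\Theta_i)\leq\mu(\Gamma). \]
\end{lemma}

\begin{proof}
  Let $\Gamma=Uh\Lambda$, $U\in\mathcal U$, and let $g_{t_i}\Lambda\to\Lambda$, $t_i\to+\infty$.
  Then $Ug_{t_i}\Lambda_\Theta\to\Gamma$, so
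  \[ Ug_{t_i}\Lambda_\Theta=U_i^{-1}V_if_i\Gamma, \]
  where $U_i\in\mathcal U$, $V_i\in\mathcal V$, $f_i\in Z$ tend to $I$. Write $U_iU=U_{\Delta_i}$ and
  put $\Theta_i=\Theta+e^{-\kappa t_i}\Delta_i$. The matrices $\Delta_i$ are bounded, and
  \[ g_{t_i}\Lambda_{\Theta_i}=U_{\Delta_i}g_{t_i}\Lambda_\Theta=V_if_i\Gamma. \]
  As $\Gamma\in\mathcal Vh'\Lambda$, the matrix $\Theta_i$ is of the required type.

  Apply the argument of Lemma \ref{l:bridge} to the last formula. We may take $\nu=\nu_i\to0$, and
  in the first case of that argument the component $\vec x$ is unchanged. Hence
  \[ \lambda_Q(\Theta_i)\geq(1+\nu_i)^{-d}\min\big(\lambda_Q(\Theta),\mu(f_i\Gamma)\big), \]
  which gives the lower bound. Now let $\vec z\in\Gamma$ be non-zero. Its $\vec x$-component is
  non-zero, since $\mu(\Gamma)>0$. So the $\vec x$-components of the points
  $g_{-t_i}V_if_i\vec z\in\Lambda_{\Theta_i}$ tend to infinity, while the values of $F$ at these
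  points tend to $F(\vec z)$. This gives the upper bound.
\end{proof}

\subsection{From chains to matrices}

A \emph{chain} from $h_0$ to $h_l$ is a sequence $h_0,\ldots,h_l\in Z$ together with bridges
$\Gamma_j$ from $h_{j-1}\Lambda$ to $h_j\Lambda$. Its \emph{level} is $\min_j\mu(\Gamma_j)$.

\begin{lemma} \label{l:Baire}
  Let $\cH\subset Z$ be a non-empty open set, invariant under the flow, on which $\mu(h\Lambda)>c$.
  Suppose that for every $h\in\cH$ and every $\e>0$ there is a chain from $h$ to a point of $\cH$
  with level in the interval $(c,c+\e)$. Then each non-empty open set of matrices contains a
  continuum of $\Theta$ with $\lambda(\Theta)=c$.
\end{lemma}

\begin{proof}
  Let $O$ be an open ball whose closure lies in the given set. The flow on $X$ is ergodic by
  Moore's theorem, so almost every lattice has a dense forward trajectory. This property is
  invariant under $\mathcal V$ and $Z$, hence $\Lambda_\Theta$ has it for almost every $\Theta$. Take
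  such a $\Theta\in O$ and any $h\in\cH$. For a suitable $t>0$ we have
  $g_t\Lambda_\Theta=U_\Delta^{-1}Vfh\Lambda$ with $U_\Delta$, $V$, $f$ as close to $I$ as we wish.
  Then $\Theta+e^{-\kappa t}\Delta$ lies in $O$ and is of type $g_{-t}fh\in\cH$. By \eqref{eq:type}
  we can fix $Q$ so that the set
  \[ E=\{\Theta\in O\,:\,\Theta\text{ is of some type in }\cH,\ \lambda_Q(\Theta)>c\} \]
  is non-empty. By semicontinuity, $\lambda_Q\geq c$ on its closure $\overline E$.

  We claim that for each positive integer $R$ the open set $O_R=\{\lambda_R<c+1/R\}$ meets
  $\overline E$ in a dense subset. Let $\Theta\in E$ be of type $h_0\in\cH$. Take a chain from $h_0$
  to $h_l\in\cH$ with level in $(c,c+1/R)$, and apply Lemma \ref{l:gluing} $l$ times. After $j$ steps
  we have a matrix of type $g_tfh_j$ with $f$ as close to $I$ as we wish. At the next step we use
  the bridge $g_tf\Gamma_{j+1}$, at which $\mu$ is as close to $\mu(\Gamma_{j+1})$ as we wish. Thus
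  the inequality $\lambda_Q>c$ is kept at every step. At the step where the level of the chain is
  attained we enter $O_R$, and we stay there by making the later perturbations small. The final
  matrix belongs to $E\cap O_R$ and is arbitrarily close to $\Theta$. The claim is proved.

  By Baire's theorem, $\overline E\cap\bigcap_RO_R$ is a dense $G_\delta$ subset of $\overline E$,
  and $\lambda=c$ on it. An isolated point of $\overline E$ would belong both to this subset and to
  $E$, where $\lambda>c$. So $\overline E$ is perfect, and the subset has the cardinality of the
  continuum.
\end{proof}

\subsection{The two bridges of a small shear}

Let $N$ be a small shear of $\Lambda$, with $\vec a,\vec b,\varphi,\chi,\tau,k(s)$ as in Section
\ref{sec:lattices}. Put
\[ s_+=\log(1+\tau),\qquad s_-=\log(1-\tau), \]
so that $s_-<-s_+<0$.

\begin{lemma} \label{l:two}
  There are bridges $\Gamma_\pm$ from $\Lambda$ to $k(s_\pm)\Lambda$ such that the function
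  \[ \psi_N(h)=\min\Big(\min_{s_-\leq s\leq0}\mu(hk(s)\Gamma_+),\
                        \min_{0\leq s\leq s_+}\mu(hk(s)\Gamma_-)\Big),\qquad h\in Z, \]
  is continuous, invariant under the flow, and satisfies
  \[ \psi_N(I)>\mu(\Lambda)/2,\qquad\psi_N(h)\leq\mu(h\Lambda). \]
\end{lemma}

\begin{proof}
  For $\sigma=\pm1$ put
  \[ \Theta=-\frac{\sigma}{1+\sigma\tau}\,\vec b\otimes\varphi,\qquad
     \Xi=\sigma(1+\sigma\tau)\,\vec a\otimes\chi. \]
  Using $\varphi(\vec a)=\tau$, $\chi(\vec b)=-\tau$ and \eqref{eq:k}, we get
  \[ U_\Theta(I+\sigma N)=
     \begin{pmatrix}
       I+\sigma\,\vec a\otimes\varphi & \sigma\,\vec a\otimes\chi \\[1mm]
       0 & I+\dfrac{\sigma}{1+\sigma\tau}\,\vec b\otimes\chi
     \end{pmatrix}
     =V_\Xi k(s_\sigma). \]
  Since $(I+\sigma N)\Lambda=\Lambda$, the lattice
  $\Gamma_\sigma=U_\Theta\Lambda=V_\Xi k(s_\sigma)\Lambda$ is a bridge. Put $\nu=\|N\|$. Then
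  $\|\Theta\|\,\|\Xi\|\leq\nu^2$. Conjugation by $k(s)$ multiplies $\Theta$ by $e^{-2s}$ and $\Xi$ by
  $e^{2s}$, so Lemma \ref{l:bridge} gives, for every $s$,
  \[ \mu(k(s)\Gamma_\sigma)\geq(1+\nu)^{-d}\min\big(\mu(k(s)\Lambda),\,\mu(k(s+s_\sigma)\Lambda)\big). \]
  In the definition of $\psi_N$ both $s$ and $s+s_\sigma$ lie in $[s_-,s_+]$. For $s$ in this segment
  $|e^{\pm s}-1|\leq\tau/(1-\nu)$, whence $\|k(-s)\|\leq(1-\nu)^{-1}$ and, by \eqref{eq:lipschitz},
  $\mu(k(s)\Lambda)\geq(1-\nu)^d\mu(\Lambda)$. Therefore
  \[ \psi_N(I)\geq(1-\nu)^{2d}\mu(\Lambda)>(1-2d\nu)\mu(\Lambda)\geq\mu(\Lambda)/2. \]
  The bridge $hk(-s_+)\Gamma_+$ ends at the recurrent lattice $h\Lambda$, so
  $\psi_N(h)\leq\mu(h\Lambda)$ by Lemma \ref{l:bridge}. Continuity follows from
  \eqref{eq:lipschitz}, and invariance from that of $\mu$.
\end{proof}

\subsection{Construction of chains}

Put $\psi=\min_i\psi_{N_i}$ and $\cH=\{h\in Z:\psi(h)>c\}$. By Lemma \ref{l:two} this set is open and
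invariant, contains $I$, and $\mu(h\Lambda)>c$ on it. It remains to construct the chains required in
Lemma \ref{l:Baire}.

For one shear $N=N_i$ define
\[ u_0=0,\qquad u_{j+1}=\begin{cases} u_j+s_+, & u_j<0, \\ u_j+s_-, & u_j\geq0. \end{cases} \]
This is an orbit of the rotation by $s_+$ of the circle $[s_-,s_+)$. As $s_+/s_-$ is irrational, every
tail of the orbit is dense. For any $h$ the points $hk_i(u_j)$ are joined consecutively by the bridges
$hk_i(u_j)\Gamma_\pm$. Hence:

\smallskip
$(*)$ for every $j\geq1$ there is a chain from $h$ to $hk_i(u_j)$ of level at least $\psi_{N_i}(h)$,
and these levels tend to $\psi_{N_i}(h)$ as $j\to\infty$.
\smallskip

Fix $h\in\cH$ and $\e>0$. Let $\mathcal A$ consist of $h$ and of all the points of $\cH$ which can be
reached from $h$ by a chain of level greater than $c$. Suppose that $\psi\geq c+\e$ on $\mathcal A$.
Then $\overline{\mathcal A}\subset\cH$. If $h'\in\overline{\mathcal A}$ and $|s|$ is small, then
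$h'k_i(s)$ lies in $\cH$ and is a limit of points $h''k_i(u_j)\in\cH$ with $h''\in\mathcal A$. By
$(*)$ these points belong to $\mathcal A$. Thus the set $\{s:h'k_i(s)\in\overline{\mathcal A}\}$ is
both open and closed, and so equals $\R$. It follows that $hH\subset\overline{\mathcal A}$, and for
all $k\in H$
\[ c<\psi(hk)\leq\mu(hk\Lambda)\leq\|h\|^d\mu(k\Lambda). \]
This contradicts \eqref{eq:descent}.

So there are $h'\in\mathcal A$ and $i$ with $c<\psi_{N_i}(h')<c+\e$. Continue the chain from $h$ to
$h'$ by the chain $(*)$ from $h'$ to $h'k_i(u_j)$. For a large $j$ with $u_j$ close to zero the
resulting chain has level in $(c,c+\e)$ and ends in $\cH$. Theorem \ref{t:shears} is proved.

\section{Proof of Theorem \ref{t:main}}

\subsection{Preliminaries}

Almost every matrix has $\lambda=0$, so only positive values need to be considered. The set
$\{\mu=C^*\}$ is compact and invariant under the flow. Fix a minimal non-empty closed invariant
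subset $Y$ of it.

\begin{lemma} \label{l:recurrent}
  If $\Lambda\in Y$ and $p$ is a positive integer, then every lattice $\Lambda'$ with
  $p\Lambda\subset\Lambda'\subset\Lambda$ is recurrent.
\end{lemma}

\begin{proof}
  The pairs consisting of a lattice $\Gamma\in Y$ and a basis of $\Gamma/p\Gamma$ form a finite
  covering $\tilde Y$ of $Y$, to which the flow lifts. A minimal subset of $\tilde Y$ projects onto
  $Y$. The group $\mathrm{GL}_d(\Z/p\Z)$ commutes with the flow and is transitive on the fibres, so
  $\tilde Y$ is a union of minimal sets. Hence all its points are recurrent. This means that
  $g_{t_i}\Lambda=\gamma_i\Lambda$, where $t_i\to+\infty$, $\gamma_i\to I$, and the automorphisms
  $\gamma_i^{-1}g_{t_i}$ act trivially on $\Lambda/p\Lambda$. Then
  $g_{t_i}\Lambda'=\gamma_i\Lambda'$.
\end{proof}

Call $\tau\in(0,1)$ \emph{exceptional} if $\log(1+\tau)/\log(1-\tau)$ is rational.

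\begin{lemma} \label{l:irrational}
  If $\tau_0>0$ and $p,p'\geq3$ are coprime integers, then $\tau_0/p$ and $\tau_0/p'$ are not both
  exceptional.
\end{lemma}

\begin{proof}
  An exceptional $\tau$ satisfies $(1+\tau)^i(1-\tau)^j=1$ with positive integers $i$, $j$. So it is
  an algebraic integer. Each of its conjugates $\tau'$ has $|1+\tau'|\leq1$ or $|1-\tau'|\leq1$,
  whence $|\tau'|\leq2$. If both numbers were exceptional, then $\tau_0/(pp')$ would be a non-zero
  algebraic integer with all its conjugates at most $2/3$ in absolute value, which is impossible.
\end{proof}

Using John's theorem, choose Euclidean norms in $\R^n$ and $\R^m$ with
$|\vec x|\leq|\vec x|_2\leq\sqrt n\,|\vec x|$ and $|\vec y|\leq|\vec y|_2\leq\sqrt m\,|\vec y|$, and
declare these two subspaces orthogonal. Then $|\vec z|\leq|\vec z|_2\leq\sqrt d\,|\vec z|$, and so
\begin{equation} \label{eq:norm}
  \|\vec v\otimes\xi\|\leq\sqrt d\,|\vec v|_2|\xi|_2.
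\end{equation}
Let $\Lambda^*$ be the lattice of linear forms taking integer values on $\Lambda$, and let
$\ell_1,\ldots,\ell_d$ denote the Euclidean successive minima. W.~Banaszczyk's transference theorem
\cite{Ban} states that for every lattice
\begin{equation} \label{eq:transference}
  \ell_1(\Lambda^*)\,\ell_d(\Lambda)\leq d,\qquad\ell_d(\Lambda^*)\,\ell_1(\Lambda)\leq d.
\end{equation}
If $\Lambda\in Y$, then every non-zero $(\varphi,\chi)\in\Lambda^*$ has $\varphi\neq0$ and
$\chi\neq0$. Otherwise the lattices $(g_t\Lambda)^*$, $t\in\R$, would contain arbitrarily short
non-zero vectors, contrary to the compactness of $Y$.

\subsection{The case $m\neq n$}

Take any $\Lambda\in Y$, a shortest non-zero $\xi=(\varphi,\chi)\in\Lambda^*$, and linearly
independent $\vec w_1,\ldots,\vec w_d\in\Lambda$ of length at most $\ell_d(\Lambda)$. We may assume
that $\xi(\vec w_1)\neq0$. By \eqref{eq:transference}, $|\xi(\vec w_j)|\leq|\xi|_2|\vec w_j|_2\leq d$.
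The lattice points
\[ \xi(\vec w_1)\vec w_j-\xi(\vec w_j)\vec w_1,\qquad j=2,\ldots,d, \]
span $\ker\xi$. The form $(\varphi,0)$ is not a multiple of $\xi$. Hence one of these points
$\vec v=(\vec a,\vec b)$, taken with a suitable sign, has $\varphi(\vec a)>0$. By \eqref{eq:norm},
\[ \|\vec v\otimes\xi\|\leq2d^{5/2}. \]
By Lemma \ref{l:irrational} we can take $p$ equal to $\lceil8d^{7/2}\rceil$ or to the next integer so
that $\varphi(\vec a)/p$ is not exceptional. Put
\[ \Lambda'=\{\vec z\in\Lambda\,:\,\xi(\vec z)\equiv0\ (\mathrm{mod}\ p)\},\qquad
   N=p^{-1}\,\vec v\otimes\xi. \]
Then $N\Lambda'\subset\Z\vec v\subset\Lambda'$ and $\|N\|\leq1/(4d)$. As $\xi$ is primitive,
$\Lambda'$ has index $p$. So the lattice $\Lambda_0=p^{-1/d}\Lambda'$ belongs to $X$, is recurrent by
Lemma \ref{l:recurrent}, has the small shear $N$, and satisfies $\mu(\Lambda_0)\geq C^*/p$. Finally,
\[ F(k(s)\vec v)=e^{(n-m)s}F(\vec v), \]
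so \eqref{eq:descent} holds. Theorem \ref{t:shears} gives all the positive values up to $C^*/(2p)$.
It remains to note that $2p\leq16d^{7/2}+4\leq10d^4$ for $d\geq3$.

\subsection{The case $m=n$}

Now $k(s)$ preserves $F(\vec v)$, and we need two linear forms instead of one.

\begin{lemma} \label{l:forms}
  There are $\Lambda\in Y$ and $\xi_i=(\varphi_i,\chi_i)\in\Lambda^*$, $i=1,2$, such that
  $|\xi_i|_2\,\ell_d(\Lambda)\leq d^3$ and at least one of the pairs $\varphi_1,\varphi_2$ and
  $\chi_1,\chi_2$ is linearly independent.
\end{lemma}

\begin{proof}
  Choose $\Lambda\in Y$ with the largest $\ell_1(\Lambda^*)$. Along the flow the squared length of a
  non-zero dual vector is a strictly convex function of $t$, so it has no local maximum. Hence
  $\Lambda^*$ has two non-proportional shortest vectors $\xi_1$, $\xi_2$. By \eqref{eq:transference}
  they satisfy the lemma, unless both pairs are dependent.

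  In that case the plane $\Pi$ spanned by $\xi_1,\xi_2$ is also spanned by $(\varphi_1,0)$ and
  $(0,\chi_1)$. Its annihilator $W=\ker\varphi_1\times\ker\chi_1$ meets $\Lambda$ in a lattice of rank
  $d-2$. The orthogonal projection of $\Lambda$ onto $W^\perp$ is dual to $\Lambda^*\cap\Pi$, so its
  determinant $\delta$ is at least $|\xi_1|_2^{-2}$.

  Put $\rho=(C^*)^{1/d}$. Take an orthonormal basis of $W^\perp$ with one vector in each of the two
  factors of $\R^n\times\R^m$. In these coordinates let $G\subset W^\perp$ be the lattice of points
  \[ \rho\sqrt n\,\big(u+w\sqrt2,\ u-w\sqrt2\big),\qquad u,w\in\Z. \]
  Every point $(\vec x,\vec y)$ of $\Lambda''=(\Lambda\cap W)\oplus G$ outside $W$ satisfies
  $|\vec x|\,|\vec y|\geq|\vec x|_2|\vec y|_2/n\geq\rho^2$. Therefore $\mu(\Lambda'')\geq C^*$, and the
  maximality of $C^*$ implies
  \[ 1\leq\det\Lambda''=2\sqrt2\,n\rho^2/\delta\leq3n\rho^2|\xi_1|_2^2. \]
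  Together with $\ell_1(\Lambda)\geq\rho$ and \eqref{eq:transference} this gives
  \[ \ell_d(\Lambda)\leq d\rho\sqrt{3n},\qquad\ell_d(\Lambda^*)\leq d/\rho. \]
  So we may replace $\xi_2$ by a vector of $\Lambda^*\setminus\Pi$ of length at most $d/\rho$.
\end{proof}

Let $\Lambda$, $\xi_1$, $\xi_2$ be as in Lemma \ref{l:forms}, and put $M=\ker\xi_1\cap\ker\xi_2$. The
argument below is symmetric in the two factors, so we assume that $\chi_1,\chi_2$ are independent.
Then for every $\vec a\in\R^n$ there is a $\vec b$ with $(\vec a,\vec b)\in M$.

Take $\vec w_1,\ldots,\vec w_d$ as before. The integers $\xi_i(\vec w_j)$ are at most $d^3$ in
absolute value. By Cramer's rule $M$ has a basis consisting of integer combinations of three of the
$\vec w_j$ with coefficients at most $2d^6$ in absolute value. Fix $i$. The form $(\varphi_i,0)$ is
non-zero at some vector of this basis. Add that vector to those at which the form vanishes, and
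change signs where necessary. We get a basis $\mathcal B_i\subset\Lambda$ of $M$ on which
$(\varphi_i,0)$ is positive, and
\[ \|\vec v\otimes\xi_i\|\leq12d^{10},\qquad\vec v\in\mathcal B_i. \]

Choose a prime $p\geq48d^{11}$ such that none of the numbers $\varphi_i(\vec a)/p$, where
$(\vec a,\vec b)\in\mathcal B_i$ and $i=1,2$, is exceptional. By Lemma \ref{l:irrational} fewer than
$2d$ primes are excluded, so by Chebyshev's estimates we may take $p\leq d^{O(1)}$. The sublattice of
$\Lambda$ defined by $\xi_1\equiv\xi_2\equiv0\pmod p$ has index at most $p^2$. Scale it to a lattice
$\Lambda_0\in X$. Then $\Lambda_0$ is recurrent, $\mu(\Lambda_0)\geq C^*/p^2$, and all the operators
$p^{-1}\,\vec v\otimes\xi_i$, $\vec v\in\mathcal B_i$, are small shears of $\Lambda_0$.

Let us verify \eqref{eq:descent}. By continuity we may replace $H$ by its closure $\overline H$. The
Lie algebra $\mathfrak h$ of $\overline H$ contains, by linearity, all the operators
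\[ D(\vec v,\xi)=\diag(\vec a\otimes\varphi,\ \vec b\otimes\chi),\qquad
   \vec v=(\vec a,\vec b)\in M,\quad\xi=(\varphi,\chi)\in\R\xi_1+\R\xi_2. \]
Fix $\vec v_0=(\vec a_0,\vec b_0)\in M$ with $\varphi_1(\vec a_0)=1$, so that $\chi_1(\vec b_0)=-1$,
and put $D_0=D(\vec v_0,\xi_1)$. For any $\vec a\in\ker\varphi_1$ take $\vec v=(\vec a,\vec b)\in M$
and $D=D(\vec v,\xi_1)$. Then $\chi_1(\vec b)=0$, and
\begin{equation} \label{eq:first}
  D-[D_0,D]=\diag(2\,\vec a\otimes\varphi_1,\ 0)\in\mathfrak h.
\end{equation}
Next, take a non-zero $\xi'=(\varphi',\chi')\in\R\xi_1+\R\xi_2$ with $\varphi'(\vec a_0)=0$, and put
$D'=D(\vec v_0,\xi')$. Then $\chi'\neq0$, $\chi'(\vec b_0)=0$, and
\begin{equation} \label{eq:second}
  D'-[D_0,D']=\diag(0,\ 2\,\vec b_0\otimes\chi')\in\mathfrak h.
\end{equation}
Choose $(\vec x,\vec y)\in\Lambda_0$ with $\varphi_1(\vec x)\neq0$ and $\chi'(\vec y)\neq0$. The
exponential of a suitable operator \eqref{eq:first} moves $\vec x$ to $\varphi_1(\vec x)\vec a_0$. The
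exponential of a suitable multiple of \eqref{eq:second} moves $\vec y$ into $\ker\chi_1$. After that
$\exp(-sD_0)$ multiplies the first component by $e^{-s}$ and fixes the second. Hence $F$ takes
arbitrarily small values on the $\overline H$-orbit of this point, and \eqref{eq:descent} holds.

Theorem \ref{t:shears} now gives all the positive values up to $C^*/(2p^2)$. This completes the proof
of Theorem \ref{t:main}.

\section{Proof of Corollary \ref{cor:explicit}}

It suffices to prove the following bound of Minkowski--Hlawka type. We use the method of Y.~Peres and
W.~Schlag \cite{PS}.

\begin{lemma}
  We have $\omega C^*\gg d^{-2}$, with an absolute implied constant.
\end{lemma}

\begin{proof}
  The product $\omega C^*$ is unchanged by linear transformations of the two norms. So we may assume
  that each norm lies between the standard Euclidean norm and $\sqrt d$ times that norm. Let $K$ be a
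  large absolute integer constant, and put
  \[ T=Kd^2,\qquad c=(41\,T\omega)^{-1},\qquad Q_j=2^{j/n},\qquad r_j=(2^{-j}c)^{1/m}. \]
  Fix a large $j_0$; in particular, $r_{j_0}<1$. For $j\geq j_0$ let $E_j$ be the set of $\Theta$ such
  that $\Lambda_\Theta$ has a point with $Q_{j-1}<|\vec x|\leq Q_j$ and $|\vec y|\leq r_j$, where for
  $j=j_0$ we allow all $0<|\vec x|\leq Q_j$. Divide $[0,1)^{mn}$ into equal dyadic cubes, called cubes
  of rank $j$, whose diameter $\delta_j$ in the operator norm satisfies
  \[ r_j/(2dQ_j)<\delta_j\leq r_j/(dQ_j). \]
  Let $E_j'$ be the union of the cubes of rank $j$ which meet $E_j$. Its points satisfy the condition
  defining $E_j$ with $r_j'=(1+1/d)r_j$ in place of $r_j$. Let $a_j$ be the volume left after
  removing $E_{j_0}',\ldots,E_j'$, with $a_j=1$ for $j<j_0$. We claim that
  \begin{equation} \label{eq:PS}
    a_{j-1}-a_j\leq15\,c\,\omega\,a_{j-T}.
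  \end{equation}

  For $j<j_0+T$ this follows by summing over $\vec x$. Indeed, $\Theta\vec x$ is uniformly distributed
  modulo $\Z^m$ for each non-zero integer $\vec x$, and for large $j_0$ the number of these $\vec x$ is
  at most twice the volume of the ball of radius $Q_j$.

  Now let $i=j-T\geq j_0$, and let $\Theta_0+R$ be a remaining cube of rank $i$, with centre $\Theta_0$.
  The body $\{|\vec x|\leq Q_i,\ |\vec y|\leq r_i\}$ has volume $c\,\omega$ and contains no non-zero
  point of $\Lambda_{\Theta_0}$. By Minkowski's second theorem, its dilation by $L=d\,2^d/(c\,\omega)$
  contains a fundamental domain $P$ of this lattice. For $\vec z=(\vec x,\vec y)$ put
  $S(\vec z)=\{\Delta:|\vec y+\Delta\vec x|\leq r_j'\}$.

  Let $Q_{j-1}<|\vec x|\leq Q_j$ and $\vec z'=(\vec x',\vec y')=\vec z+(\vec u,\vec w)$, where
  $(\vec u,\vec w)\in P$. For large $K$ the number $LQ_i/Q_j\leq41Kd^3\,2^{d-Kd}$ is smaller than any
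  prescribed negative power of $d$. In particular, $Q_j/4\leq|\vec x'|\leq(1+1/d)Q_j$. Take a linear
  form $\eta$ of norm $1/|\vec x'|$ with $\eta(\vec x')=1$. The affine map
  \[ \Delta\mapsto\Delta-(\vec w+\Delta\vec u)\otimes\eta \]
  sends $S(\vec z)$ into $S(\vec z')$. Its Jacobian is $(1-\eta(\vec u))^m\geq1/2$. It moves the points
  of $R$ by at most $12\,d\,\delta_iLQ_i/Q_j$, and $R$ contains a ball of radius $d^{-O(1)}\delta_i$
  about the origin. So it sends $R$ into $R'=(1+d^{-2})R$. Hence
  \[ \vol(R\cap S(\vec z))\leq2\vol(R'\cap S(\vec z')). \]
  Integrate over $P$, sum over the points $\vec z\in\Lambda_{\Theta_0}$ with
  $Q_{j-1}<|\vec x|\leq Q_j$, and apply Fubini's theorem. We get
  \[ \vol\big((\Theta_0+R)\cap E_j'\big)\leq2(1+1/d)^d\,c\,\omega\vol R'\leq15\,c\,\omega\vol R, \]
  which proves \eqref{eq:PS}.

  Since $15\,c\,\omega<1/(eT)$ and $(1-1/T)^{T-1}\geq1/e$, it follows from \eqref{eq:PS} by induction
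  that $a_j\geq(1-1/T)a_{j-1}>0$. So the closures of the remaining sets have a common point $\Theta$.
  It satisfies $\lambda(\Theta)\geq Q_{j-1}^nr_j^m=c/2$, and \eqref{eq:C} completes the proof.
\end{proof}

\begin{remark}
  Theorem \ref{t:main} does not decide whether $\LL$ contains all of $[0,C)$. On the part of this
  interval which it leaves uncovered, $\LL$ is dense by Theorem \ref{t:Kleinbock}. Apart from a
  factor of $2$, the whole loss in our argument is the index of the sublattice.
\end{remark}

\end{document}
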